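\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}

\title{On the subcritical and critical multiplicative chaos of random permutation matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We regard the modulus of the characteristic polynomial of an Ewens permutation matrix, raised to a power $\beta>0$, as the density of a measure on the unit circle. After a normalization depending only on the number of cycles, this measure converges in distribution to a nonzero Poissonian chaos if and only if $\beta$ is below an explicit threshold. At the threshold, we get a nonzero limit after dividing by the probability that a Gaussian walk stays below the logarithms of the cycle lengths. For permutations of order $n$, this probability is $(\log n)^{-\gamma+o(1)}$ with $\gamma>1/2$, whereas the exponent is $1/2$ for Gaussian chaos.
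\end{abstract}

\subsection*{Notation}
We write $\T=\mathbb{R}/\mathbb{Z}$, $e(t)=\exp(2\pi\sqrt{-1}\,t)$, $z^-=\max(-z,0)$, and $\|t\|$ for the distance from $t$ to $\mathbb{Z}$. Both $A\ll B$ and $A=\mathcal{O}(B)$ mean $|A|\le CB$. The positive constants $C,c$ may change from line to line and may depend on the parameters $\theta,\beta$. Other dependences are announced or shown as subscripts. Finite measures on $\T$ carry the weak topology.

\section{Introduction}

According to the picture proposed by Fyodorov, Hiary and Keating \cite{FHK}, the large values of the characteristic polynomial of a random matrix are described by a multiplicative chaos. For the Circular Unitary Ensemble, the powers of its modulus, divided by their expectations, converge to Gaussian multiplicative chaos in the whole subcritical phase, by the work of Webb \cite{We} and of Nikula, Saksman and Webb \cite{NSW}. Lambert and Najnudel \cite{LN} have treated the Circular Beta Ensemble. At the critical power, Gaussian chaos requires an additional factor, the square root of the number of scales \cite{AS,DRSV}. Such a critical limit has recently been obtained for matrices with independent entries by Cai, Fang and Guo \cite{CFG}.

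For permutation matrices, the logarithm of the characteristic polynomial satisfies a central limit theorem at sufficiently irrational points of the circle \cite{HKOS}. Inside the disc, the polynomial converges to the exponential of a Poisson series \cite{CLZ,Fr}. Cook and Zeitouni \cite{CZ} found the leading order of its maximum on the circle. Lu \cite{Lu} has recently found the next order, which involves the persistence exponent of Mallein and Mi\l o\'s \cite{MM1}. To our knowledge, the convergence to a chaos on the circle has remained open for every value of the power. We prove it here in the whole subcritical phase and at the critical point, for all the Ewens measures.

Our starting point is an idea of Bahier and Najnudel \cite{BN}. They write a linear statistic of the eigenvalues as a sum over the cycles, and extract from it a multiple of a number of cycles. This multiple carries all the Gaussian fluctuations. The Feller coupling turns the remainder into a functional of a Poisson process, which converges without normalization. We apply this splitting to the logarithm of the characteristic polynomial, at all the points of the circle at once. It shows that the right normalization is an exponential of the number of cycles, and not an expectation.

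Let $\theta>0$ and let $\sigma_n$ follow the Ewens($\theta$) distribution on $\mathfrak{S}_n$: the probability of a permutation is proportional to $\theta$ raised to its number of cycles. Let $K_n$ be the number of cycles of $\sigma_n$, let $M^{\sigma_n}$ be its matrix, and let $Z_n(t)=\det(I-e(t)M^{\sigma_n})$. For $\beta>0$, set
\[
\lambda=\lambda(\beta)=\log\int_\T|1-e(u)|^\beta du=\log\frac{\Gamma(1+\beta)}{\Gamma(1+\beta/2)^2},
\qquad \phi(u)=e^{-\lambda}|1-e(u)|^\beta .
\]
We study the random measure
\[
\mu_{n,\beta}(dt)=e^{-\lambda K_n}|Z_n(t)|^\beta\,dt .
\]
Let $X$ be the image by $\log\phi$ of a random point of $\T$ with density $\phi$. Its mean and variance are
\[
H=H(\beta)=\beta\lambda'(\beta)-\lambda(\beta),\qquad v=\beta^2\lambda''(\beta).
\]
The function $H$ increases from $0$ to $\infty$, and we define $\beta_c$ by $\theta H(\beta_c)=1$. For $\theta=1$, this is the number $11.746\ldots$ appearing in \cite{CZ}.

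Two more definitions are needed at the critical point. Let $(B_i)$ be a random walk with $\mathcal{N}(0,v)$ steps. If a permutation $\sigma$ has cycle lengths $x_1\le\dots\le x_K$, we put
\[
p(\sigma)=\P\left(B_i+iH\le\log x_i\ \text{ for all } i\le K\right),
\]
where only the walk is random. Next, for independent standard Brownian motions $b$ and $b'$, it is proven in \cite{MM1} that almost surely
\[
\P\left(1+b_s\ge a\,b'_s\ \text{ for all } s\le T\mid b'\right)=T^{-\gamma(a)+o(1)}\qquad(T\to\infty),
\]
where $\gamma(a)$ is deterministic and $\gamma(a)>1/2$ for $a\ne0$.

\begin{theorem}\label{thm:main}
Let $\theta,\beta>0$, and let $n$ go to infinity.
\begin{enumerate}
\item[(i)] If $\beta<\beta_c$, then $\mu_{n,\beta}$ converges in distribution to a random measure which is almost surely finite, without atoms, and of full support. This measure is the limit in probability, as $m\to\infty$, of
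\[
\prod_{\ell<2^m}\phi(\ell t)^{W_\ell}\,dt,
\]
where the $W_\ell$ are independent Poisson variables with means $\theta/\ell$.
\item[(ii)] If $\beta=\beta_c$, then $\mu_{n,\beta}/p(\sigma_n)$ converges in distribution to a random measure which is almost surely finite, without atoms, and of full support. Moreover, in probability,
\[
\frac{\log p(\sigma_n)}{\log\log n}\longrightarrow-\gamma\left(\frac1{\theta\sqrt v}\right)<-\frac12 .
\]
\item[(iii)] If $\beta>\beta_c$, then $\mu_{n,\beta}(\T)\to0$ in probability. More precisely, in probability,
\[
\frac1{\log n}\log\int_\T|Z_n(t)|^\beta dt\longrightarrow\theta\lambda'(\beta_c)\beta-1<\theta\lambda(\beta).
\]
\end{enumerate}
\end{theorem}

The main results are (i) and (ii). The freezing in (iii) is a short consequence of them, in agreement with the known size of the maximum. We do not identify a renormalized limit for $\beta>\beta_c$.

Several tools come from earlier work. The conditioning on coarse cycle counts and the separation of major and minor arcs are from \cite{CZ}. Truncated second moments are classical in this subject \cite{AS,Be}. Quenched barrier probabilities govern the maximum of branching random walks in a time-random environment \cite{MM2,Kr}, and they are used for permutations in \cite{Lu}. This analogy has also been announced by Cook and Gu for a related Poisson model. Log-concavity is applied to such probabilities in \cite{MM1}. To get convergence, we need to know them up to a factor $1+o(1)$. This precision comes from Lemma~\ref{lem:wall}, which holds for a large class of deterministic barriers.

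\section{Expression of $\mu_{n,\beta}$ in terms of the cycle lengths}

Let $a_{n,\ell}$ be the number of $\ell$-cycles of $\sigma_n$. Each of them contributes a factor $1-e(\ell t)$ to $Z_n(t)$. Hence
\begin{equation}\label{eq:split}
\beta\log|Z_n(t)|=\lambda K_n+\sum_{\ell\le n}a_{n,\ell}\log\phi(\ell t),
\qquad
\mu_{n,\beta}(dt)=\prod_{\ell\le n}\phi(\ell t)^{a_{n,\ell}}dt .
\end{equation}
Since $\int_\T\log|1-e(u)|du=0$, Jensen's inequality gives $\lambda>0$. The Fourier coefficients of $\phi$ are $\mathcal{O}(|h|^{-1-\beta})$, so they are summable. As $\phi$ is a probability density, $\hat\phi(0)=1$ and $|\hat\phi(h)|<1$ for $h\ne0$.

We now describe the Poisson version of \eqref{eq:split}. Let $T_1<T_2<\cdots$ be a Poisson process of rate $\theta$, so that the points $e^{T_j}$ have the scale-invariant intensity $\theta\,dx/x$ on $(1,\infty)$. Let $W_\ell$ be the number of $T_j$ between the harmonic numbers of orders $\ell-1$ and $\ell$. Consider the multiset containing $W_\ell$ copies of each $\ell$, and let $\ell_{(j)}$ be its $j$-th smallest element. Then
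\begin{equation}\label{eq:T}
0\le T_j-\log\ell_{(j)}\le1 .
\end{equation}
Let $L_j$ be the power of two such that $L_j\le\ell_{(j)}<2L_j$. We call $(L_j)$ the \emph{environment}. By the law of the iterated logarithm, almost surely,
\begin{equation}\label{eq:env}
\log L_j=j/\theta+\mathcal{O}\left(\sqrt j\log(j+1)\right),
\end{equation}
with a random implied constant.

We shuffle the elements uniformly inside each dyadic block, and call the resulting sequence $\ell_1,\ell_2,\dots$. Given the environment, the $\ell_j$ are independent, and $\P(\ell_j=\ell)$ is proportional to $1/\ell$ on $[L_j,2L_j)$. We set
\begin{align*}
D_j(t)&=\prod_{i\le j}\phi(\ell_it), & \rho_j(dt)&=D_j(t)\,dt, & Y_j(t)&=\log D_j(t)-jH,\\
w_j&=\log L_j-jH, & p_k&=\P(B_i\le w_i\ \forall i\le k).
\end{align*}
In the definition of $p_k$ the environment is frozen. Most of the article is devoted to the following statement.

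\begin{proposition}\label{prop:poisson}
Let $\beta\le\beta_c$ and fix an environment satisfying \eqref{eq:env}. Conditionally on it, $\rho_k/p_k$ converges in probability to a measure $\rho_\infty$ which is almost surely finite, without atoms, and of full support.
\end{proposition}

\section{The Feller coupling}

The Feller coupling \cite{ABT} realizes the $a_{n,\ell}$ and the $W_\ell$ on one probability space. By \cite[Lemma 4.4]{BD}, it satisfies
\begin{equation}\label{eq:feller}
\E|a_{n,\ell}-W_\ell|\ll 1/n\qquad(1\le\ell\le n/2).
\end{equation}
This takes care of the short cycles. The long ones are not Poissonian, and each of them multiplies the density by a nonconstant function. We show that these factors average out.

For a power of two $b$, let $k(b)=\sum_{\ell<b}W_\ell$. For $0<\varepsilon<1/4$, let $b(n,\varepsilon)$ be the power of two in $(\varepsilon n/2,\varepsilon n]$.

\begin{lemma}\label{lem:long}
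For each $b$, let $c_b$ be a positive function of $(W_\ell)_{\ell<b}$. Assume that $\rho_{k(b)}/c_b$ converges in probability, as $b\to\infty$, to a finite measure $\mu$ without atoms. Then, for every continuous $f$ and every $\eta>0$,
\[
\lim_{\varepsilon\to0}\limsup_{n\to\infty}\P\left(\left|\frac{\mu_{n,\beta}(f)}{c_{b(n,\varepsilon)}}-\mu(f)\right|>\eta\right)=0 .
\]
\end{lemma}

\begin{proof}
It suffices to take $f(t)=e(mt)$, $m\in\mathbb{Z}$, since the case $m=0$ controls the total mass. Write $b=b(n,\varepsilon)$. Let $\rho$ be obtained from $\rho_{k(b)}/c_b$ by substituting $a_{n,\ell}$ for $W_\ell$, and put $\hat\rho(m)=\int e(mt)\rho(dt)$. By \eqref{eq:feller}, the substitution changes nothing with probability $1-\mathcal{O}(\varepsilon)$.

Let $N$ be the number of cycles of length at least $b$, and $n'$ their total length. By \eqref{eq:feller}, $\E(n-n')\ll\varepsilon n$ and $\E N\ll\log(1/\varepsilon)$. Also, with probability $1-\mathcal{O}(\sqrt\varepsilon)$, the number of cycles with length in $[b,\sqrt\varepsilon n]$ equals a Poisson variable of mean $\frac\theta2\log(1/\varepsilon)+\mathcal{O}(1)$. Hence, for any fixed $N_0\ge2$, we can assume
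\[
N_0\le N\le\varepsilon^{-1/2},\qquad n'\ge3n/4,
\]
at the cost of a probability which tends to zero with $\varepsilon$.

Condition on $N$ and on $(a_{n,\ell})_{\ell<b}$. By the Ewens sampling formula, the long cycle lengths $x_1,\dots,x_N$, listed in random order, have a law proportional to $1/(x_1\cdots x_N)$ on the set $\{x_i\ge b,\ \sum x_i=n'\}$. Since $n'-Nb\ge n/4$, this set has $\gg_\varepsilon n^{N-1}$ elements. Thus each value of $(x_1,\dots,x_{N-1})$ has probability $\mathcal{O}_\varepsilon(n^{1-N})$. Now
\[
\int_\T f(t)\prod_{i\le N}\phi(x_it)\,\rho(dt)=\sum_{h\in\mathbb{Z}^N}\hat\phi(h_1)\cdots\hat\phi(h_N)\,\hat\rho(m+h\cdot x).
\]
The term $h=0$ is $\rho(f)$. The other vectors with equal coordinates contribute at most $\rho(\T)\sum_{g\ne0}|\hat\phi(g)|^{N_0}$ in modulus, which is small for $N_0$ large.

For each remaining vector, $g=h_i-h_N$ is nonzero for some $i<N$. We eliminate $x_N$ and sum over $x_i$. The conditional expectation of $|\hat\rho(m+h\cdot x)|^2$ is then
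\[
\ll_\varepsilon\sup_{y\in\mathbb{Z}}\frac1n\sum_{x\le n}|\hat\rho(y+gx)|^2
\le\iint\min\left(1,\frac1{n\|g(s-t)\|}\right)\rho(ds)\rho(dt).
\]
With $\rho_{k(b)}/c_b$ in place of $\rho$, the last integral tends to zero in probability, because $\mu\otimes\mu$ does not charge $\{\|g(s-t)\|=0\}$. The integral is at most $\rho(\T)^2$, and $\hat\phi$ is summable. Dominated convergence in $h$ and the conditional Markov inequality finish the proof.
\end{proof}

\section{Random walks below a wall}

We say that a real sequence $(w_i)$ is an \emph{$A$-wall} if $w_i\ge-A\sqrt i\log(i+1)$ for all $i\ge1$. When $\beta\le\beta_c$, the sequence of Section 2 is an $A$-wall for some $A$, by \eqref{eq:env}. In this section, $w$ is any deterministic $A$-wall, $p_k=\P(B_i\le w_i\ \forall i\le k)$, and the constants may depend on $A$.

\begin{lemma}\label{lem:wall}
Let $I$ be a finite set of positive integers, and let $0=u_0\le u_1\le\cdots$. Then
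\[
0\le\log\frac{\P(B_i\le w_i+u_i\ \forall i\in I)}{\P(B_i\le w_i\ \forall i\in I)}
\ll\sum_{i\le\max I}(u_i-u_{i-1})\frac{\log(i+1)}{\sqrt i}.
\]
\end{lemma}

In particular, raising the wall after time $m\ge2$ changes the logarithm of the probability by $\mathcal{O}(um^{-1/2}\log m)$ if it is raised by a constant $u$, and by $\mathcal{O}(m^{-1/4}\log m)$ if it is raised by $\mathcal{O}(i^{1/4})$.

\begin{proof}
Let $\P^*$ be the law of the walk conditioned on $\{B_i\le w_i\ \forall i\in I\}$. Let $\pi_i\ge0$ be the derivative, with respect to $w_i$, of the logarithm of the probability of this event, and let $d_j=\sum_{i\ge j}\pi_i$. It is enough to prove
\begin{equation}\label{eq:pressure}
d_j\ll\log(j+1)/\sqrt j .
\end{equation}
Indeed, $\sum u_i\pi_i=\sum(u_i-u_{i-1})d_i$, and we can integrate along the $A$-walls $w+\tau u$, $0\le\tau\le1$.

Raising the wall from time $j$ on amounts to lowering the $j$-th step. Differentiating the Gaussian density gives $\E^*(B_j-B_{j-1})=-vd_j$. As $(d_j)$ is nonincreasing,
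\begin{equation}\label{eq:mean}
\E^*B_i\le-v\,i\,d_i .
\end{equation}
Let $i\in I$, and let $g$ be the density of $B_i$ under $\P^*$. It is supported on $(-\infty,w_i]$, and $\pi_i=g(w_i)$. By Pr\'ekopa's theorem, $g(x)e^{x^2/(2vi)}$ is log-concave. If $x_0$ is the mode of $g$, then $g(x)e^{(x-x_0)^2/(2vi)}$ is log-concave and maximal at $x_0$. Therefore $|B_i-x_0|$ is stochastically dominated under $\P^*$ by $|\mathcal{N}(0,vi)|$. In particular $x_0\le\E^*B_i+\sqrt{vi}$.

Suppose that $d_i\ge C_1\log(i+1)/\sqrt i$, with $C_1$ large in terms of $A$ and $v$. Then \eqref{eq:mean} gives $w_i-x_0\ge1+3\sqrt{vi}\log(i+1)$. Since $g$ decreases on $[x_0,w_i]$,
\[
\pi_i\le\P^*(B_i\ge w_i-1)\le e^{-\frac92\log^2(i+1)}\le(i+1)^{-3}.
\]
This bound is trivial for $i\notin I$, where $\pi_i=0$. Given $j$, let $j'\ge j$ be the first index with $d_{j'}<C_1\log(j'+1)/\sqrt{j'}$. It exists because $d_i=0$ for $i>\max I$. Then $d_j\le d_{j'}+\sum_{i\ge j}(i+1)^{-3}$, which proves \eqref{eq:pressure}.
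\end{proof}

For $j\ge2$ and $z\in\mathbb{R}$, define
\begin{align*}
q^\delta_{j,k}(z)&=\P\left(z+B_i-B_j\le w_i+\delta i^{1/4}\ \text{ for } j<i\le k\right),\\
R_j(z)&=\exp\left(C_0\log^3j+C_0\,z^-\frac{\log j}{\sqrt j}\right),
\end{align*}
where $C_0$ is a large constant and $q^\delta_{j,k}=1$ for $k\le j$.

\begin{lemma}\label{lem:ratio}
\begin{enumerate}
\item[(i)] For all $j\ge2$, $k$ and $z$, we have $q^3_{j,k}(z)\le R_j(z)\,p_k$.
\item[(ii)] For fixed $j$ and $z$, the ratio $q^0_{j,k}(z)/p_k$ has a finite and positive limit as $k\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If the wall is raised by $C\sqrt i\log(i+1)$ with $C$ large, a union bound shows that the walk stays below it with probability at least $1/2$. Lemma~\ref{lem:wall} then gives $p_j\ge e^{-C\log^3j}$, which settles the case $k\le j$.

Let $k>j$. By monotonicity we can assume $z=-u\le0$. Restricting to $\{B_j\le0\}$ and using Lemma~\ref{lem:wall}, we get
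\begin{align*}
\tfrac12\,q^3_{j,k}(-u)&\le\P\left(B_i\le w_i+3i^{1/4}+u\ \text{ for } j<i\le k\right)\\
&\ll e^{Cu\log j/\sqrt j}\,\P\left(B_i\le w_i\ \text{ for } j<i\le k\right).
\end{align*}
The last probability is at most $p_k/p_j$, by Harris's inequality for decreasing events of the independent steps.

(ii) Let $z<z'$, and consider the densities at time $k$ of the two walks started from $z$ and $z'$ and killed above $w$. The ratio of the second density to the first is nondecreasing. Indeed, this holds after one step, and it is preserved by truncation and by convolution with the Gaussian kernel, which is totally positive. Hence the conditional probability of surviving one more step is at least as large from $z$ as from $z'$. It follows that $q^0_{j,k}(z)/q^0_{j,k}(0)$ is monotonic in $k$, for each $z$.

We now apply Lemma~\ref{lem:wall} to the shifted walls $(w_{j+i}-z^+)_{i\ge1}$, where $z^+=\max(z,0)$. It shows that this ratio is at most $e^{C_jz^-}$, and at least a positive quantity independent of $k$. So it converges to a positive limit. By dominated convergence, so does
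\[
\frac{p_k}{q^0_{j,k}(0)}=\E\left[\one_{\{B_i\le w_i\ \forall i\le j\}}\frac{q^0_{j,k}(B_j)}{q^0_{j,k}(0)}\right].\qedhere
\]
\end{proof}

We now pass to non-Gaussian walks, in dimension $d\in\{1,2\}$. Let $\xi$ be a vector of $d$ independent copies of $X-H$; note that $\E e^{|X|/2}<\infty$. Let $j\ge2$, and let $(\xi_i)_{i>j}$ be independent vectors such that
\begin{equation}\label{eq:adm}
\E e^{|\xi_i|/2}\ll1,\qquad\mathcal{W}_1(\xi_i,\xi)\ll\exp(-ci^{1/8}).
\end{equation}
Here $|\cdot|$ is the supremum norm and $\mathcal{W}_1$ is the Wasserstein distance between the laws. For $z\in\mathbb{R}^d$, put $V_i=z+\xi_{j+1}+\dots+\xi_i$. For $k_1,\dots,k_d\ge j$ and $m\ge j$, put
\[
\Pi=p_{k_1}\cdots p_{k_d},\qquad
S^\pm_m=\left\{V^r_i\le w_i\pm i^{1/4}\ \text{ for } r\le d,\ m<i\le k_r\right\}.
\]

\begin{lemma}\label{lem:walk}
The following holds if $C_0$ is large enough in terms of $A$ and of the constants in \eqref{eq:adm}. In (ii)--(iv), $j$ and $z$ are fixed, and limits in $k$ mean that all the $k_r$ go to infinity.
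\begin{enumerate}
\item[(i)] $\P(S^+_j)\le\Pi\prod_rR_j(z_r)$.
\item[(ii)] $\P(S_j^-)/\Pi$ converges. This remains true if the laws of the $\xi_i$ with $i>\min_rk_r$ vary with the $k_r$, subject to \eqref{eq:adm}.
\item[(iii)] $\lim_{m\to\infty}\limsup_k\P(S^+_j\setminus S^-_m)/\Pi=0$.
\item[(iv)] $\liminf_k\P(S^-_m)/\Pi>0$ for $m$ large enough.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Koml\'os--Major--Tusn\'ady theorem \cite{KMT}. It states that a centered random walk whose i.i.d.\ steps have an exponential moment can be coupled with the Gaussian walk of the same variance in such a way that their largest distance up to time $N$ exceeds $C\log N+x$ with probability $\mathcal{O}(e^{-cx})$.

First couple each $\xi_i$ optimally with a copy $\tilde\xi_i$ of $\xi$. Then apply the theorem to the $\tilde\xi_i$, independently in each coordinate and in each time block $(2^a,2^{a+1}]$. We obtain a walk $(U_i)_{i\ge j}$, started from $z$, whose coordinates are independent and have $\mathcal{N}(0,v)$ steps.

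In the rest of the proof, $m,m',m_0$ are powers of two larger than $j$. Let
\[
E_m=\Big\{\max_{j<i\le m}|V_i-U_i|>m^{1/4}\Big\}.
\]
The steps of $U$ after time $m$ are independent of both walks up to time $m$. Moreover $\P(E_m)\ll e^{-m^c}$. To see this, bound $|\xi_i-\tilde\xi_i|$ by the first part of \eqref{eq:adm} for $i\le m^{1/8}$, and by the second part and Markov's inequality for $i>m^{1/8}$. Then add the errors of the $\mathcal{O}(\log m)$ blocks.

Almost surely, only finitely many $E_m$ occur. If no $E_{m'}$ with $m'>m$ occurs, then $|V_i-U_i|\le2i^{1/4}$ for all $i>m$. Let
\[
G_m=\left\{U^r_i\le w_i+3i^{1/4}\ \text{ for } r\le d,\ m<i\le k_r\right\},
\]
and define $G_j$ in the same way. By Lemma~\ref{lem:ratio} (i), the Cauchy--Schwarz inequality and the Gaussian law of $U_m$,
\begin{equation}\label{eq:fail}
\P(E_m\cap G_m)\le\Pi\,\E\Big[\one_{E_m}\prod_rR_m(U^r_m)\Big]\ll e^{-m^c}\,\Pi\prod_rR_j(z_r),
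\end{equation}
after decreasing $c$ and increasing $C_0$ in the last expression.

(i) Considering the last $E_m$ which occurs, we get $S^+_j\subset G_j\cup\bigcup_m(E_m\cap G_m)$. We conclude by Lemma~\ref{lem:ratio} (i) and \eqref{eq:fail}, increasing $C_0$ once more.

(ii) and (iii). Let $m_0<m\le\min k_r$. Let $F_m$ be the event that $U^r_i\le w_i-3i^{1/4}$ for all $r$ and all $m<i\le k_r$, and let
\[
\mathcal{N}=(G_{m_0}\setminus F_m)\cup\bigcup_{m'>m_0}(E_{m'}\cap G_{m'}).
\]
Lemma~\ref{lem:wall}, applied to each coordinate of $U$, gives
\[
\P(G_{m_0}\setminus F_m)\ll_{j,z}m^{-1/4}(\log m)\,\P(G_{m_0}),
\]
and Lemma~\ref{lem:ratio} (i) gives $\P(G_{m_0})\ll_{j,z,m_0}\Pi$. Together with \eqref{eq:fail}, this shows that $\P(\mathcal{N})/\Pi$ is arbitrarily small, uniformly in the $k_r$, if we first choose $m_0$ large and then $m$ large. Since $S_j^+\setminus S_m^-\subset\mathcal{N}$, we get (iii).

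Let $S'$ be the event that $V$ satisfies the constraints of $S^-_j$ up to time $m$, and that $U_i^r\le w_i$ for all $r$ and all $m<i\le k_r$. The symmetric difference of $S'$ and $S^-_j$ is also contained in $\mathcal{N}$. Moreover,
\[
\frac{\P(S')}\Pi=\E\left[\one_{\{V^r_i\le w_i-i^{1/4}\ \forall r,\ j<i\le m\}}\prod_r\frac{q^0_{m,k_r}(U^r_m)}{p_{k_r}}\right].
\]
This involves only the blocks up to time $m$, and it converges by Lemma~\ref{lem:ratio} and dominated convergence. Cauchy's criterion gives (ii).

(iv) For $m$ large, Lemmas~\ref{lem:wall} and \ref{lem:ratio} (ii) give $\P(F_m)\ge\frac12\prod_rq^0_{j,k_r}(z_r)\gg_{j,z}\Pi$. Since $F_m\setminus S^-_m\subset\bigcup_{m'>m}(E_{m'}\cap G_{m'})$, we conclude by \eqref{eq:fail}.
\end{proof}

\section{Resonant angles}

Until the end of the proof of Proposition~\ref{prop:poisson}, we fix an environment satisfying \eqref{eq:env}. Probabilities are conditional on it, and constants may depend on it. Abel summation gives
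\begin{equation}\label{eq:abel}
|\E\,e(\ell_jx)|\le\frac1{L_j\|x\|}.
\end{equation}
Let $Q_j=\exp(j^{1/8})$. We say that $\mathbf{t}\in\T^d$ is \emph{resonant at step $j$}, and write $\mathbf{t}\in\mathcal{R}^d_j$, if $\|h\cdot\mathbf{t}\|\le Q_j/L_j$ for some $h\in\mathbb{Z}^d$ with $0<|h|\le Q_j$. For $d\le2$,
\begin{equation}\label{eq:leb}
\mathrm{Leb}(\mathcal{R}^d_j)\ll Q_j^3/L_j .
\end{equation}
Hence almost every $\mathbf{t}$ is resonant at finitely many steps only. By \emph{tilting $\ell_i$ at $\mathbf{t}$}, we mean weighting its law by $\prod_r\phi(\ell_it_r)$ and normalizing.

\begin{lemma}\label{lem:tilt}
Uniformly for $i$ large and $\mathbf{t}\notin\mathcal{R}^d_i$, we have $\E\prod_r\phi(\ell_it_r)=1+\mathcal{O}(Q_i^{-c})$. Moreover, when $\ell_i$ is tilted at $\mathbf{t}$, the vector $\xi_i=(\log\phi(\ell_it_r)-H)_{r\le d}$ satisfies \eqref{eq:adm}.
\end{lemma}

\begin{proof}
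Let $F$ be a function on $\T^d$ with bounded H\"older norm of exponent $\alpha\in(0,1)$. Its Fej\'er mean of order $M=\lfloor Q_i^{1/4}\rfloor$ approximates it uniformly within $\mathcal{O}(M^{-\alpha})$. By \eqref{eq:abel},
\[
\E F(\ell_i\mathbf{t})-\int_{\T^d}F\ll M^{-\alpha}+M^2/Q_i\ll Q_i^{-c}.
\]
We apply this to $\prod_r\phi(u_r)$, and to $g\big((\log\phi(u_r))_r\big)\prod_r\phi(u_r)$, where $g$ is $1$-Lipschitz and $g(0)=0$. These functions are H\"older uniformly in $g$. Indeed, $\phi$ is H\"older, and the $r$-th partial derivative of $g((\log x_r)_r)\prod_r x_r$ is $\mathcal{O}(1+|\log x_r|)$ on $(0,\max\phi]^d$. The bound on $\mathcal{W}_1$ follows by Kantorovich--Rubinstein duality. The exponential moment is bounded because $\phi\,e^{|\log\phi|/2}$ is bounded.
\end{proof}

We fix $j_0$ so large that Lemma~\ref{lem:tilt} applies for $i>j_0$, with errors at most $1/2$, and that $C_0\log j/\sqrt j\le1/4$ for $j\ge j_0$. Products of the normalizing constants over non-resonant steps $i>j_0$ then stay between two positive constants. Also, for $j\ge j_0$,
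\begin{equation}\label{eq:incr}
y\mapsto e^yR_j(y)\quad\text{is increasing.}
\end{equation}
We will also need the following consequence of Bernstein's inequality: for a polynomial $P$ of degree at most $N$, with $N\ge1$,
\begin{equation}\label{eq:bern}
\max_t|P(e(t))|^\beta\ll N\int_\T|P(e(t))|^\beta dt .
\end{equation}

\begin{lemma}\label{lem:sup}
Almost surely, for all $j$ large enough:
\begin{enumerate}
\item[(i)] $D_j(t)\le1$ for all $t\in\mathcal{R}^1_j$;
\item[(ii)] $Y_j(t)\le w_j+j^{1/4}$ for all $t\in\T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\tau=e^{-\lambda/\beta}<1$. Since $|1-\tau e(u)|^2\ge\tau|1-e(u)|^2$,
\[
\log\phi(u)\le\psi(u):=-\frac\lambda2-\beta\sum_{h\ge1}\frac{\tau^h}h\cos(2\pi hu).
\]
The mean of $\cos(2\pi\ell_ix)$ is nonnegative if $L_i\|x\|\le1/8$, and is at least $-1/(L_i\|x\|)$ otherwise. These lower bounds, summed over the distinct values of $L_i$, give at least $-16$. By \eqref{eq:env}, each value is taken by $\mathcal{O}(\sqrt j\log j)$ indices $i\le j$. Thus, uniformly in $t$,
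\[
\sum_{i\le j}\E\psi(\ell_it)\le-\lambda j/2+\mathcal{O}(\sqrt j\log j).
\]
By Hoeffding's inequality, $\sum_{i\le j}\psi(\ell_it)$ exceeds $-\lambda j/4$ with probability $\mathcal{O}(e^{-cj})$. This sum is $\mathcal{O}(jL_j)$-Lipschitz in $t$, and $\mathcal{R}_j^1$ is covered by $\mathcal{O}(jQ_j^3)$ arcs of length $1/(jL_j)$. A union bound and the Borel--Cantelli lemma give (i).

(ii) Fix $J\ge j_0$. For $j>J$, let $i(t)$ be the last step in $(J,j]$ at which $t$ is resonant, with $i(t)=J$ if there is none. By Lemma~\ref{lem:tilt}, the variable $\int_\T\prod_{i(t)<i\le j}\phi(\ell_it)\,dt$ has bounded mean. Hence it is almost surely at most $j^2$ for $j$ large. On the event that (i) holds at all the steps after $J$, we deduce $\rho_j(\T)\le(\max\phi)^Jj^2$ for $j$ large. Then \eqref{eq:bern}, with $N=2jL_j$, gives $\max D_j\ll_Jj^3L_j$. This implies (ii) on that event, and we let $J\to\infty$.
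\end{proof}

\section{Proof of Theorem~\ref{thm:main} (i) and (ii)}

Assume $\beta\le\beta_c$. For $J\ge j_0$, let $\mathcal{T}_J$ be the set of $t\in\T$ which are resonant at no step after $J$. For $k>J$, define
\[
\nu^J_k(dt)=\frac1{p_k}\,\one_{\mathcal{T}_J}(t)\,\one_{\{Y_i(t)\le w_i-i^{1/4}\text{ for }J<i\le k\}}\,\rho_k(dt).
\]
These measures increase with $J$ and are bounded by $\rho_k/p_k$. We show that they converge in $L^2$, and then that they carry nearly all the mass.

\begin{proposition}\label{prop:L2}
For each $J\ge j_0$, there is a finite random measure $\nu^J$, almost surely without atoms, such that $\nu^J_k(f)\to\nu^J(f)$ in $L^2$ for every continuous $f$.
\end{proposition}

\begin{proof}
For $J<k\le k'$, let $\Phi_{k,k'}(s,t)$ be the density of $\E[\nu_k^J\otimes\nu^J_{k'}]$. It vanishes unless $s,t\in\mathcal{T}_J$, which we now assume. Let $j$ be the last step in $(J,k]$ at which $(s,t)$ is resonant, with $j=J$ if there is none.

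We condition on $\ell_1,\dots,\ell_j$. For $j<i\le k$, we tilt $\ell_i$ at $(s,t)$. For $k<i\le k'$, we tilt it at $t$, and we take an independent copy of $X-H$ as the first coordinate of $\xi_i$. After $k'$, we use copies of $\xi$. By Lemma~\ref{lem:tilt}, we can apply Lemma~\ref{lem:walk} with $z=(Y_j(s),Y_j(t))$ and $(k_1,k_2)=(k,k')$.

For almost every $(s,t)$, the index $j$ does not depend on $k$ when $k$ is large. The product of the normalizing constants converges, and $(\ell_1,\dots,\ell_j)$ takes finitely many values. By Lemma~\ref{lem:walk} (ii), $\Phi_{k,k'}(s,t)$ therefore converges as $k,k'\to\infty$.

It remains to dominate $\Phi_{k,k'}$. If $j=J$, Lemma~\ref{lem:walk} (i) and \eqref{eq:incr} give $\Phi_{k,k'}\ll_J1$. If $j>J$, we keep the constraint on $Y_j(s)$, and get
\[
\Phi_{k,k'}(s,t)\ll\E\left[\one_{\{Y_j(s)\le w_j-j^{1/4}\}}D_j(s)R_j(Y_j(s))\cdot D_j(t)R_j(Y_j(t))\right].
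\]
By \eqref{eq:incr}, and since $w$ is an $A$-wall, the factors involving $s$ are bounded by
\[
L_je^{-j^{1/4}}R_j(w_j-j^{1/4})\le L_j\exp\left(-j^{1/4}+C\log^3j\right).
\]
For the other factors, we tilt $\ell_i$ at $t$ for $J<i\le j$. The steps of $Y_i(t)$ then have summable means and bounded exponential moments. So, for $\eta=C_0\log j/\sqrt j$, the tilted mean of $\exp(\eta(Y_j(t)-Y_J(t))^-)$ is $\mathcal{O}(e^{C\eta^2j})$. The first $J$ factors contribute $\mathcal{O}_J(1)$. Hence $\E[D_j(t)R_j(Y_j(t))]\ll_J\exp(C\log^3j)$. Altogether, uniformly in $k$ and $k'$,
\[
\Phi_{k,k'}\ll_J1+\sum_{j>J}L_j\exp\left(-j^{1/4}/2\right)\one_{\mathcal{R}^2_j}.
\]
The right-hand side is integrable on $\T^2$ by \eqref{eq:leb}, since $Q_j^3=\exp(3j^{1/8})$.

Thus $\E[\nu^J_k(f)\nu^J_{k'}(f)]$ converges as $k,k'\to\infty$, which means that $\nu^J_k(f)$ is a Cauchy sequence in $L^2$. Using a countable dense family of functions $f$, we obtain the measure $\nu^J$. The measure $\E[\nu^J\otimes\nu^J]$ has density $\lim\Phi_{k,k}$. It does not charge the diagonal, so $\nu^J$ has no atoms.
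\end{proof}

\begin{proposition}\label{prop:rest}
For every $\eta>0$,
\[
\lim_{J\to\infty}\limsup_{k\to\infty}\P\left(\rho_k(\T)/p_k-\nu^J_k(\T)>\eta\right)=0 .
\]
\end{proposition}

\begin{proof}
Fix $J_0\ge j_0$, and let $\mathcal{A}$ be the event that both conclusions of Lemma~\ref{lem:sup} hold at all the steps after $J_0$. Its probability is close to one for $J_0$ large. Let $\Psi^J_k(t)$ be the density of $\E[\one_{\mathcal{A}}(\rho_k/p_k-\nu_k^J)]$. It suffices to show that $\lim_J\limsup_k\int\Psi_k^J=0$.

Let $j$ be the last step in $(J_0,k]$ at which $t$ is resonant, with $j=J_0$ if there is none. On $\mathcal{A}$, we have $Y_i(t)\le w_i+i^{1/4}$ for $j<i\le k$, and $D_j(t)\le1$ if $j>J_0$. We keep only these constraints, and tilt $\ell_i$ at $t$ for $j<i\le k$. Lemma~\ref{lem:walk} (i) and \eqref{eq:incr} give
\[
\Psi^J_k\ll_{J_0}1+\sum_{j>J_0}R_j(-jH)\,\one_{\mathcal{R}^1_j}.
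\]
This bound is integrable by \eqref{eq:leb} and \eqref{eq:env}, since $R_j(-jH)\le\exp(C\sqrt j\log j)$.

For almost every $t$, the index $j$ does not depend on $k$ when $k$ is large, and $t\in\mathcal{T}_J$ for $J\ge j$. Only the event $S^+_j\setminus S^-_J$ then contributes to $\Psi_k^J(t)$. By Lemma~\ref{lem:walk} (iii), $\lim_J\limsup_k\Psi^J_k(t)=0$. We conclude by the reverse Fatou lemma and dominated convergence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poisson}]
By the two previous propositions, $\rho_k/p_k$ converges in probability to the increasing limit $\rho_\infty$ of the measures $\nu^J$, and this limit is finite. It has no atoms, since the $\nu^J$ have none.

Let $I$ be an open arc, and let $f\ge0$ be a nonzero continuous function supported in $I$. Almost every $t$ is irrational and belongs to some $\mathcal{T}_j$. For such a $t$, Lemma~\ref{lem:walk} (iv) shows that the density of $\E\nu^J_k$ at $t$ has a positive lower limit in $k$, when $J$ is large. By Fatou's lemma and the convergence in $L^2$, we get $\E\nu^J(f)>0$ for some $J$. Hence $\P(\rho_\infty(I)>0)>0$.

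Now resample $\ell_1,\dots,\ell_j$ independently, and denote the new objects with primes. Passing to the limit in $D_j\rho'_k=D'_j\rho_k$, we get $D_j\rho'_\infty=D'_j\rho_\infty$. The functions $D_j$ and $D'_j$ have finitely many zeros, and the two measures have no atoms, so these measures have the same null sets. Thus the event $\{\rho_\infty(I)>0\}$ does not depend on $\ell_1,\dots,\ell_j$, for any $j$. By Kolmogorov's zero-one law, it has probability one. We conclude by taking a countable basis of arcs.
\end{proof}

We now return to permutations. Since $k(b)$ is a function of the environment, Proposition~\ref{prop:poisson} shows that $\rho_{k(b)}/p_{k(b)}\to\rho_\infty$ in unconditional probability.

\medskip
\noindent\underline{Proof of (i).} If $\beta<\beta_c$, then $w_i$ grows linearly, by \eqref{eq:env}. Harris's inequality shows that $p_k$ decreases to a limit $p_\infty\ge\prod_i\P(B_i\le w_i)>0$. Hence $\rho_{k(b)}\to p_\infty\rho_\infty$, and we apply Lemma~\ref{lem:long} with $c_b=1$.

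\medskip
\noindent\underline{Proof of (ii).} Let $p'_k$ be defined as $p_k$, with the wall $w'_i=\log\ell_{(i)}-iH$. We have $w\le w'\le w+1$. By Lemma~\ref{lem:wall}, $1\le p'_k/p_k\ll1$, and replacing $w'$ by $w$ after time $m$ multiplies $p'_k$ by $1+\mathcal{O}(m^{-1/2}\log m)$. After this replacement, the ratio to $p_k$ converges, by Lemma~\ref{lem:ratio} and dominated convergence. So $p'_k/p_k$ has almost surely a finite and positive limit. We can therefore apply Lemma~\ref{lem:long} with $c_b=p'_{k(b)}$, and the limit $\mu$ is a positive multiple of $\rho_\infty$.

Let $b=b(n,\varepsilon)$ and $k=k(b)$. Outside an event of probability $\mathcal{O}(\varepsilon)$, the $k$ shortest cycles of $\sigma_n$ have lengths $\ell_{(1)},\dots,\ell_{(k)}$, and there are at most $2/\varepsilon$ other cycles. In this case $p(\sigma_n)\le p'_k$. Conversely, by Lemma~\ref{lem:wall}, requiring in addition that $B_k\le w'_k-k^{1/4}$ multiplies $p'_k$ by $1-o(1)$. Given this, the remaining constraints in $p(\sigma_n)$ hold with probability $1-o(1)$, because they concern a bounded number of steps and longer cycles. Hence $p(\sigma_n)/c_b\to1$ outside the exceptional event. Letting $\varepsilon\to0$, we get $\mu_{n,\beta}/p(\sigma_n)\to\mu$ in probability.

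For the size of $p(\sigma_n)$, we use the discrete version of the result of \cite{MM1}. Let $B$ be a centered Gaussian walk with step variance $v$, and let $B'$ be an independent centered walk whose steps have variance $v'$ and an exponential moment. Then almost surely
\[
\P\left(B_i\le1+B'_i\ \forall i\le k\mid B'\right)=k^{-\gamma(\sqrt{v'/v})+o(1)}.
\]
Here $H=1/\theta$, and we take $B'_i=T_i-i/\theta$, so that $v'=\theta^{-2}$. By \eqref{eq:T}, the walls $w'$ and $1+B'$ differ by a bounded amount. By Lemma~\ref{lem:wall}, the corresponding probabilities differ by a bounded factor. Since $k(b)\sim\theta\log n$, the proof is complete. \qed

\section{Proof of Theorem~\ref{thm:main} (iii) and related statements}

Let $\Lambda_n(\beta)=\log\int_\T|Z_n|^\beta$. Recall that $(K_n-\theta\log n)/\sqrt{\theta\log n}$ converges to a standard Gaussian variable \cite{ABT}. For $\beta\le\beta_c$, parts (i) and (ii) give
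\begin{equation}\label{eq:free}
\Lambda_n(\beta)=\lambda(\beta)K_n+\mathcal{O}(\log\log n)
\end{equation}
with probability tending to one. In particular, $\Lambda_n(\beta)/\log n\to\theta\lambda(\beta)$ in this range.

Let $\beta>\beta_c$. We bound $|Z_n|^{\beta-\beta_c}$ by its maximum, and apply \eqref{eq:bern} with the exponent $\beta_c$. This gives
\[
\Lambda_n(\beta)\le\frac\beta{\beta_c}\left(\Lambda_n(\beta_c)+\log n\right)-\log n+\mathcal{O}(1).
\]
Since $1+\theta\lambda(\beta_c)=\theta\beta_c\lambda'(\beta_c)$, we get the upper bound in (iii). For $\beta'<\beta_c$, the convexity of $\Lambda_n$ gives
\[
\Lambda_n(\beta)\ge\Lambda_n(\beta_c)+(\beta-\beta_c)\frac{\Lambda_n(\beta_c)-\Lambda_n(\beta')}{\beta_c-\beta'}.
\]
We divide by $\log n$, and let $n\to\infty$ and then $\beta'\to\beta_c$. This gives the matching lower bound. The limit is the tangent to the strictly convex function $\theta\lambda$ at $\beta_c$, so it is smaller than $\theta\lambda(\beta)$. Hence $\mu_{n,\beta}(\T)\to0$ in probability. \qed

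\medskip
The theorem and \eqref{eq:free} also yield two statements in which neither $K_n$ nor $p(\sigma_n)$ appears.

\begin{corollary}\label{cor}
Let $0<\beta\le\beta_c$. The probability measure with density proportional to $|Z_n|^\beta$ converges in distribution to a random probability measure without atoms and of full support. Moreover,
\[
\frac{\Lambda_n(\beta)-\theta\lambda(\beta)\log n}{\lambda(\beta)\sqrt{\theta\log n}}\overset{d}{\underset{n\to\infty}{\longrightarrow}}\mathcal{N}(0,1).
\]
\end{corollary}

\begin{example}
For $\beta=2$, we have $\lambda=\log2$, $H=1-\log2$ and $v=\pi^2/3-3$. By Parseval's identity, $\int_\T|Z_n|^2$ is the sum $\Sigma_n$ of the squares of the coefficients of the characteristic polynomial. Hence $2^{-K_n}\Sigma_n$ converges in distribution to a positive variable if $\theta<1/(1-\log2)\approx3.259$, and to zero otherwise. When $\theta=1/(1-\log 2)$, it is $(\log n)^{-\gamma(a)+o(1)}$ in probability, with $a=(1-\log2)/\sqrt{\pi^2/3-3}$.
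\end{example}

\subsubsection*{Some counterexamples}
The following features of the Gaussian theory fail for permutations.
\begin{itemize}
\item For $\beta\le\beta_c$, no deterministic normalization of $|Z_n|^\beta dt$, and in particular not the expected total mass, gives an almost surely finite and nonzero limit. Indeed, by Corollary~\ref{cor}, the logarithm of the total mass fluctuates on the scale $\sqrt{\log n}$.
\item The Gaussian critical normalization is too small: $\sqrt{\log n}\,\mu_{n,\beta_c}$ tends to zero in probability, by Theorem~\ref{thm:main} (ii).
\item There is no chaos for negative powers. Since $Z_n$ vanishes to order $K_n$ at $t=0$, for any fixed $\beta<0$ the integral of $|Z_n|^\beta$ is infinite with probability tending to one.
\end{itemize}

\end{document}
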